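\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\I{{\mathcal I}}
\def\tld{\widetilde}
\def\tS{\widetilde\Sigma}
\def\tX{\widetilde X}
\def\tU{\widetilde U}
\def\tG{\widetilde G}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\pr}{pr}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}

\begin{document}
\title{On the Nielsen realization problem\\ for subgroups of finite index}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $S$ be a closed oriented surface of genus at least three. We prove that no finite index subgroup of its mapping class group, or even of its Torelli group, can be realized by area-preserving homeomorphisms. In fact, a realization cannot preserve any probability measure. The same theorem shows that the Birman exact sequence does not virtually split in genus three, the case left open by Chen and Salter. The proof takes place in the centralizer of a separating Dehn twist.
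\end{abstract}

\section{Introduction and statement of the results}\label{S:intro}

In 1987, Morita \cite{Morita} showed that if $S$ is a closed oriented surface of large genus $g$, then no finite index subgroup of the mapping class group $\Mod(S)$ can be realized by $C^2$ diffeomorphisms. Here a {\em realization} of $\Gamma\subset\Mod(S)$ is a homomorphism $\Gamma\to\Homeo^+(S)$ which chooses a representative in each mapping class. Markovic \cite{Markovic}, and then Markovic and \v{S}ari\'c \cite{MS} for all $g\geqslant2$, proved that the whole group $\Mod(S)$ has no realization at all. Their proofs use relations which are lost in subgroups of finite index, while Morita's obstruction is lost for homeomorphisms. Whether a subgroup of finite index can be realized by homeomorphisms is a well known question (see \cite{Farb,MT}).

The closest earlier result is due to Chen and Markovic \cite{CM}: for large enough genus, the Torelli group $\I(S)$, which is the kernel of the action on $H_1(S;\Z)$, has no realization by area-preserving homeomorphisms. This does not apply to finite index subgroups which fail to contain $\I(S)$, and for these, as far as we know, the area-preserving problem has remained open. We shall solve it for all $g\geqslant3$.

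The natural statement concerns actions on arbitrary compact spaces. Let $\Pi=\pi_1(S)$, which we identify with its group of inner automorphisms. For $\Gamma\subset\Mod(S)\subset\Out(\Pi)$, let $\tld\Gamma\subset\Aut(\Pi)$ be the preimage of $\Gamma$. The {\em Birman exact sequence} over $\Gamma$ is
\begin{equation}\label{E:Birman}
1\longrightarrow\Pi\longrightarrow\tld\Gamma\longrightarrow\Gamma\longrightarrow1 .
\end{equation}
A {\em compact model} of $\Gamma$ is an action of $\tld\Gamma$ by homeomorphisms on a nonempty locally compact metrizable space $\tX$, such that $\Pi$ acts freely, properly discontinuously and cocompactly. Then $\Gamma$ acts on the compact space $X=\tX/\Pi$. Our main result is:

\begin{theorem}\label{T:main}
Let $g\geqslant3$, and let $\Gamma\subset\Mod(S)$ contain a finite index subgroup of $\I(S)$. For every compact model of $\Gamma$, the action of $\Gamma$ on $X$ preserves no Borel probability measure.
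\end{theorem}

Given a realization of $\Gamma$, the lifts of its homeomorphisms to the universal cover of $S$ form a group, which conjugation on $\Pi$ identifies with $\tld\Gamma$. This is a compact model with $X=S$. Hence:

\begin{cor}\label{C:Nielsen}
Let $g\geqslant3$, and let $\Gamma$ have finite index in $\Mod(S)$ or in $\I(S)$. No realization of $\Gamma$ preserves a Borel probability measure on $S$. In particular, $\Gamma$ cannot be realized by area-preserving homeomorphisms, nor by homeomorphisms with a common finite orbit.
\end{cor}

At the other extreme, a splitting $s$ of (\ref{E:Birman}) gives the compact model $\tX=\tld\Gamma/s(\Gamma)$, for which $X$ is a point. So we also obtain:

\begin{cor}\label{C:Birman}
For $g\geqslant3$, the Birman exact sequence does not split over any finite index subgroup of $\Mod(S)$ or of $\I(S)$.
\end{cor}

For $g\geqslant4$ this is a theorem of Chen and Salter \cite{CS}, who repaired an argument of Mess \cite{Mess}. The new case is $g=3$, where Luo and Watanabe \cite{LW} had treated the finite index subgroups of $\Mod(S)$ which contain the Johnson kernel. Since the sequence virtually splits for $g=2$, the question is now answered for all closed hyperbolic surfaces. We do not settle the realization problem for actions without an invariant measure, nor in genus two; example~\ref{E:sharp} shows that arguments valid for all compact models cannot do so.

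Our method has parallels with the description of centralizers of braids by Gonz\'alez-Meneses and Wiest \cite{GW}. They collapse the reduction curves of a braid, map its centralizer to a group of {\em tubular} braids, and use that whatever commutes with a pseudo-Anosov map preserves its foliations and is governed by a stretch factor. We take as a tube a one-holed torus in $S$. Moving this tube around, each point $x$ of a compact model defines a map $y_x$ of the hyperbolic plane, which records the position of $x$ as a function of the position of the tube. A single $y_x$ has no reason to commute with anything, but an invariant measure makes the family $(y_x)$ commute {\em in distribution} with the tubular pseudo-Anosov maps. The main new step is that this suffices for almost every $y_x$ to have two stretch factors. We deduce that almost every point travels with the tube, and this cannot hold for two disjoint tubes.

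Let us point out some ideas that we borrow. The use of handle-pushing subgroups is due to Mess, and the plan of classifying the induced maps of the collapsed surface and then using a coincidence obstruction is that of Chen and Salter. They work with homomorphisms and cohomology classes, on both sides of a separating curve. The passage from approximate to exact equivariance is Handel's global shadowing \cite{Handel}, in the version with trees due to Fathi \cite{Fathi}; shadowing was brought to the realization problem by Markovic.

The paper is arranged as follows. Section~\ref{S:pre} contains notation and standard facts. In section~\ref{S:red} we move one tube and construct the maps $y_x$, and in section~\ref{S:pA} we determine them using pseudo-Anosov maps. In section~\ref{S:two} we compare two tubes and prove theorem~\ref{T:main}.

\section{Prerequisites from Nielsen-Thurston theory}\label{S:pre}

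General references are \cite{FM,FLP}. From now on $g\geqslant3$. For two maps to a metric space, $f\approx f'$ means that their distance is bounded, uniformly in all the variables.

\subsection{Tubes}

A {\em tube} is a one-holed torus $Z\subset S$. Replacing $Z$ by a disk with centre $z$, we get a closed surface $\Sigma$ of genus $g-1\geqslant2$. Let $\pi=\pi_1(\Sigma,z)$, identified with its group of inner automorphisms. After choosing a path from the base point of $S$ to $Z$, we have an epimorphism $\rho\colon\Pi\to\pi$, whose kernel is normally generated by $\pi_1(Z)$.

Let $M_Z\subset\Mod(S)$ be the stabilizer of $Z$, that is, the centralizer of the Dehn twist $T$ along $\partial Z$. There are two homomorphisms
$$\alpha,\ \beta\colon\ \tld M_Z\longrightarrow\Aut(\pi).$$
The first is the induced action on $\Pi/\ker\rho$, and it restricts to $\rho$ on $\Pi$. The second is the {\em tubular} homomorphism: it factors through $M_Z$, and it collapses $Z$ to $z$, giving an element of $\Mod(\Sigma,z)\subset\Aut(\pi)$. They agree in $\Out(\pi)$. As $\rho$ is onto, every element of $M_Z$ has a preimage $F$ with $\alpha(F)=\beta(F)$.

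Fix a hyperbolic metric $d$ on $\Sigma$ and on its universal cover $\tS$, and let $U$ be the unit tangent bundle of $\Sigma$. The mapping classes supported outside $Z$ which become trivial in $\Mod(\Sigma)$ form the {\em pushing subgroup} $K$. It is normal in $M_Z$, contained in $\I(S)$, and isomorphic to $\pi_1(U)$. On $K$, the map $\beta$ is the projection $\pi_1(U)\to\pi$, with kernel $\langle T\rangle$ (see \cite[\S4.2]{FM}).

A {\em lifted homeomorphism} of $\tS$ is a lift of a homeomorphism of $\Sigma$. It is a quasi-isometry, and it induces an automorphism of $\pi$ by conjugation. Two lifted homeomorphisms inducing the same automorphism are at bounded distance from each other.

\subsection{Pseudo-Anosov maps}

We call a pseudo-Anosov map {\em trivalent} if all its singularities have three prongs.

\begin{lemma}\label{L:trivalent}
The group $\I(\Sigma)$ contains a trivalent pseudo-Anosov class.
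\end{lemma}

\begin{proof}
The horizontal and vertical foliations identify the space of nonzero quadratic differentials over Teichm\"uller space with an open set of pairs of measured foliations \cite{GM}. So the differentials with simple zeros give a nonempty open set $O\subset\mathcal{PMF}\times\mathcal{PMF}$. By Thurston's construction, the normal subgroup $\I(\Sigma)$ contains a pseudo-Anosov class. Since $\Mod(\Sigma)$ acts minimally on $\mathcal{PMF}$, this class has conjugates $\phi_1,\phi_2$ with no common fixed point, such that the attracting point of $\phi_1$ and the repelling point of $\phi_2$ form a pair in $O$. By the usual north-south argument, $\phi_1^m\phi_2^m$ is pseudo-Anosov for large $m$, and its pair of fixed points converges to this pair. So it is trivalent for large $m$.
\end{proof}

Let $\phi\colon\tS\to\tS$ be a lift of a trivalent pseudo-Anosov homeomorphism. In the associated flat structure, it stretches the horizontal direction by $\lambda>1$ and the vertical one by $\lambda^{-1}$. Let $T^+$ and $T^-$ be the $\R$-trees of vertical and of horizontal leaves of $\tS$, respectively, where the three prongs at a singularity count as one leaf. We denote by $\pr^\pm\colon\tS\to T^\pm$ the projections, by $\overline T^\pm$ the metric completions, and by $d^\pm$ both the metrics and their pull-backs to $\tS$. So $\phi$ multiplies $d^\pm$ by $\lambda^{\pm1}$. A horizontal segment is {\em regular} if it contains no singularity. We shall use the following standard facts, and their analogues for $T^-$.
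\begin{enumerate}
\item[(F1)] Flat geodesics project monotonically to geodesics of both trees. Hence $d_1=d^++d^-$ is a proper metric on $\tS$, bi-Lipschitz to the flat metric and quasi-isometric to $d$.
\item[(F2)] The components of the complement of a point of $T^+$ correspond to those of the complement of the leaf in $\tS$, and they are unbounded. The projection of a horizontal segment contains infinitely many branch points.
\item[(F3)] Every arc of $T^+$ is locally the projection of a regular horizontal segment.
\item[(F4)] A pseudo-Anosov homeomorphism of a closed surface is ergodic for the flat area.
\end{enumerate}
Trivalence is needed for (F3): any two of the three sectors at a singular vertical leaf share a prong, so they are joined by a short horizontal segment crossing that prong.

The next lemma is the form of global shadowing that we need.

\begin{lemma}\label{L:shadow}
Let $F$ be a bijection of a set $W$, and let $k\colon W\to\tS$ satisfy $k\circ F\approx\phi\circ k$. Then the limits
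$$k^\pm=\lim_{n\to\pm\infty}\phi^{-n}\circ\pr^\pm\circ\,k\circ F^n\colon\ W\longrightarrow\overline T^\pm$$
exist uniformly. Moreover $k^\pm\approx\pr^\pm\circ\,k$ and $k^\pm\circ F=\phi\circ k^\pm$.
\end{lemma}

\begin{proof}
Consecutive terms are at distance at most $C\lambda^{-|n|}$, for some constant $C$. This gives the first two claims, and a shift of the index gives the third.
\end{proof}

We close this section by showing that neither the genus nor the measure can be dropped from theorem~\ref{T:main}.

\begin{example}\label{E:sharp}
In genus two, the finite index subgroup of $\Mod(S)$ which fixes a given Weierstrass point lifts to the mapping class group of $S$ with that point marked. So it has a compact model in which $X$ is a point. In every genus $g\geqslant2$, the action of $\Aut(\Pi)$ on the triples of distinct points of the circle $\partial\Pi$ gives a compact model of the whole group $\Mod(S)$.
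\end{example}

\section{The reducible part: moving a tube}\label{S:red}

A compact model restricts to subgroups. So we assume from now on that $\Gamma$ has finite index in $\I(S)$, and we fix a compact model $\tX$ of $\Gamma$ and a tube $Z$. Put $\Gamma_Z=\Gamma\cap M_Z$ and $G=\Gamma\cap K$. Then $G$ is normal in $\Gamma_Z$ and of finite index in $K$. Both $\alpha$ and $\beta$ send $\tG$ into $\pi$, and $\pi'=\beta(G)$ has finite index in $\pi$. No measure is used in this section.

Every class in $\I(\Sigma)$ comes from a class in $\I(S)$ supported outside $Z$, and a power of the latter lies in $\Gamma_Z$. Hence every trivalent pseudo-Anosov class in $\I(\Sigma)$ has a power for which there are a lift $\phi$ and an element $F\in\tld\Gamma_Z$ such that $\phi$ induces $\alpha(F)=\beta(F)$. We call $(F,\phi)$ an {\em admissible pair}. Such pairs exist by lemma~\ref{L:trivalent}.

\subsection{The maps $y_x$}

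Fix $\varepsilon>0$ smaller than the injectivity radius of $\Sigma$. Identify $\partial Z$ with the boundary of a standard hyperbolic disk of radius $\varepsilon$, and extend this identification to a continuous map from $Z$ to the disk. For $u\in U$, remove from $\Sigma$ the $\varepsilon$-disk around the foot of $u$, and glue in $Z$, using $u$ to fix the angle. These surfaces form a bundle $E\to U$ with fibre $S$, whose monodromy is the isomorphism $\pi_1(U)\cong K$. Thus $\pi_1(E)=\tld K$.

Mapping each copy of $Z$ to its disk gives a map $q\colon E\to\Sigma$. The homomorphism $q_*$ extends $\rho$, so conjugation by $q_*(\gamma)$ is the automorphism $\alpha(\gamma)$. That is, $q_*=\alpha$. On universal covers we obtain an $\alpha$-equivariant map $\tld q\colon\tld E\to\tS$, a bundle $\tld E\to\tU$ with fibre $\R^2$, and the $\beta$-equivariant foot map $\tU\to\tS$, which has fibre $\R$.

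The group $\tG$ acts freely, properly discontinuously and cocompactly on $\tU\times\tX$. So
$$(\tld E\times\tX)/\tG\longrightarrow(\tU\times\tX)/\tG$$
is a bundle with fibre $\R^2$ over a compact metrizable space, and it has a section. In other words, there is a continuous $\tG$-equivariant map $\Psi\colon\tU\times\tX\to\tld E$ commuting with the projections to $\tU$. The map $Y=\tld q\circ\Psi$ satisfies
\begin{equation}\label{E:Y}
Y(\gamma u,\gamma x)=\alpha(\gamma)\,Y(u,x)\qquad(\gamma\in\tG).
\end{equation}
Choose a continuous section $\nu\colon\tS\to\tU$ of the foot map, and a point $p_0\in\tS$. We define
$$y_x(p)=Y(\nu(p),x),\qquad\kappa(x)=y_x(p_0).$$
The map $\kappa\colon\tX\to\tS$ is continuous and $\rho$-equivariant. Finally, choose $t\in\tG$ which projects to a generator of $G\cap\langle T\rangle$. Multiplying it by an element of $\Pi$, we can assume that $\alpha(t)=1$.

\begin{lemma}\label{L:kappa}
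\begin{enumerate}
\item[(a)] If $F\in\tld\Gamma_Z$, and the lifted homeomorphism $f$ induces $\alpha(F)$, then $\kappa\circ F\approx f\circ\kappa$.
\item[(b)] The distance $d(\kappa(t^jx),\kappa(x))$ is bounded, independently of $j\in\Z$ and $x\in\tX$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $d(\kappa(Fx),f\kappa(x))$ is continuous and $\Pi$-invariant, and $X$ is compact. This proves (a).

For (b), take an admissible pair $(F,\phi)$. By (a), lemma~\ref{L:shadow} applies to $\kappa$. As $T$ is central in $M_Z$, the commutator of $F^n$ and $t$ lies in $\Pi\cap\ker\alpha=\ker\rho$. Using this and (a), we get $\kappa(F^ntx)=\kappa(tF^nx)\approx\kappa(F^nx)$. The bounded error disappears in the limit, so $\kappa^\pm\circ t=\kappa^\pm$. Hence $\kappa^\pm(t^jx)=\kappa^\pm(x)$ for all $j$. Since $\kappa^\pm\approx\pr^\pm\circ\,\kappa$, the result follows from (F1).
\end{proof}

\begin{prop}\label{P:y}
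There is a constant $C$ such that, for all $x\in\tX$ and $p,p'\in\tS$:
\begin{enumerate}
\item[(a)] $d(y_x(p),y_x(p'))\leqslant C\,d(p,p')+C$.
\item[(b)] $d\big(y_{\gamma x}(\beta(\gamma)p),\ \alpha(\gamma)y_x(p)\big)\leqslant C$ for all $\gamma\in\tG$.
\end{enumerate}
Moreover:
\begin{enumerate}
\item[(c)] Fix $F\in\tld\Gamma_Z$, and lifted homeomorphisms $f_\alpha,f_\beta$ inducing $\alpha(F),\beta(F)$. Then $y_{Fx}(f_\beta(p))\approx f_\alpha(y_x(p))$, uniformly in $x$ and $p$.
\end{enumerate}
\end{prop}

\begin{proof}
We claim that $d(Y(u,x),Y(u',x))$ is uniformly bounded when the feet of $u$ and $u'$ are at distance at most $1$. By (\ref{E:Y}), we can suppose that $u$ lies in a fixed compact set. Since $\tU/\langle t\rangle\to\tS$ is a circle bundle, there is an integer $j$ such that $t^{-j}u'$ also lies in a fixed compact set. For $v$ in a compact set one has $Y(v,x)\approx\kappa(x)$, because the distance between them is continuous and $\Pi$-invariant. So lemma~\ref{L:kappa}(b) gives
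$$Y(u',x)=Y(t^{-j}u',t^{-j}x)\approx\kappa(t^{-j}x)\approx\kappa(x)\approx Y(u,x),$$
as claimed. Subdividing a geodesic, we get (a). The points $\nu(\beta(\gamma)p)$ and $\gamma\nu(p)$ have the same foot, so the claim and (\ref{E:Y}) give (b).

For (c), choose $\gamma\in\tG$ such that $\beta(\gamma)p_0$ is at uniformly bounded distance from $p$, and put $\gamma'=F\gamma F^{-1}\in\tG$. Then $f_\beta(p)\approx\beta(\gamma')p_0$. By (a), (b) and lemma~\ref{L:kappa}(a),
\begin{align*}
y_{Fx}(f_\beta(p))&\approx\alpha(\gamma')\,\kappa(\gamma'^{-1}Fx)=\alpha(\gamma')\,\kappa(F\gamma^{-1}x)\\
&\approx\alpha(\gamma')f_\alpha\,\kappa(\gamma^{-1}x)=f_\alpha\,\alpha(\gamma)\,\kappa(\gamma^{-1}x)\approx f_\alpha(y_x(p)).\qedhere
\end{align*}
\end{proof}

\subsection{A coincidence at infinity}

So far we have not used that $Z$ is not a disk. This enters through a Brouwer type argument.

\begin{prop}\label{P:Brouwer}
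For every $x\in\tX$ and every $a\in\pi$, there is a sequence $p_n\in\tS$ such that $p_n$ and $a^{-1}y_x(p_n)$ converge to the same point of the circle $\partial\tS$. In particular, $y_x$ is unbounded.
\end{prop}

\begin{proof}
Pull back the bundle $E$ to $\tU$, and then pull back the covering $\tS\to\Sigma$ by $q$. We get a bundle $\widehat E\to\tU$, and $\tld q$ factors through $\widehat E$. A point $u\in\tU$ determines a unit vector at its foot $p$. The fibre of $\widehat E$ over $u$ is the plane $\tS$, with the $\varepsilon$-disks around the points of the orbit $\pi p$ replaced by copies of $Z$.

In this fibre, map every copy of $Z$ to its disk, except the one at $ap$. Then apply the orientation-preserving isometry which takes the unit vector $au$ to a fixed one. This defines a continuous map $\widehat E\to Z^+$, where $Z^+$ is a hyperbolic plane with one fixed $\varepsilon$-disk replaced by $Z$. Composing with $p\mapsto\Psi(\nu(p),x)$, we obtain a continuous map $\omega\colon\tS\to Z^+$.

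Let $C_n$ be the circle of radius $n$ around $p_0$. Suppose that, for all $p\in C_n$, the point $a^{-1}y_x(p)$ is at distance greater than $\varepsilon$ from $p$, and is not on the outward radial ray from $p$. The unit vector at $p$ pointing towards $a^{-1}y_x(p)$ is then never the outward normal. So it has winding number $1$ along $C_n$ with respect to the vector field $\nu$, which is defined on the whole plane. This means that $\omega(C_n)$ lies in the annulus $Z^+\setminus Z$ and goes once around it. But $\omega(C_n)$ is null-homotopic in $Z^+$ and $\partial Z$ is not, a contradiction.

Hence there is $p_n\in C_n$ such that $a^{-1}y_x(p_n)$ is within $\varepsilon$ of $p_n$, or on the outward ray from $p_n$. A convergent subsequence has the required property.
\end{proof}

\section{The pseudo-Anosov part}\label{S:pA}

Suppose now that $\Gamma$ preserves a Borel probability measure $\mu$ on $X$. A property holds for {\em almost every} $x\in\tX$ if it holds outside the preimage of a $\mu$-null set. The aim of this section is to show that almost every point travels with the tube:

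\begin{theorem}\label{T:follow}
For almost every $x\in\tX$ there is a unique $a(x)\in\pi$ such that $y_x$ is at bounded distance from the deck transformation $a(x)$. The function $a$ is Borel, and
\begin{equation}\label{E:a}
a(Fx)=\alpha(F)\,a(x)\,\beta(F)^{-1}\quad\text{in }\Aut(\pi),\qquad\text{for all }F\in\tld\Gamma_Z .
\end{equation}
\end{theorem}

We first work with one pseudo-Anosov map, and then with all of them.

\subsection{Two stretch factors}

Fix an admissible pair $(F,\phi)$. Since $F$ normalizes $\tG$, the map $\phi$ normalizes $\pi'$. So it descends to a pseudo-Anosov homeomorphism of the closed surface $\Sigma'=\tS/\pi'$.

By proposition~\ref{P:y}(c), lemma~\ref{L:shadow} applies to the map $(x,p)\mapsto y_x(p)$ and the bijection $(x,p)\mapsto(Fx,\phi p)$. We obtain maps
$$y_x^\pm(p)=\lim_{n\to\pm\infty}\phi^{-n}\pr^\pm y_{F^nx}(\phi^np)\ \in\ \overline T^\pm,$$
continuous in $(x,p)$, with $y^\pm_x\approx\pr^\pm\circ\,y_x$. They satisfy
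\begin{equation}\label{E:exact}
y^\pm_{Fx}(\phi p)=\phi\,y^\pm_x(p),\qquad y^\pm_{\gamma x}(\beta(\gamma)p)=\alpha(\gamma)\,y^\pm_x(p)\quad(\gamma\in\tG).
\end{equation}
For the second equality, apply proposition~\ref{P:y}(b) to the elements $F^n\gamma F^{-n}$: the error is bounded independently of $n$, so it disappears in the limit. Next, $\lambda^{-|n|}d_1(\phi^np,\phi^np')$ tends to $d^\pm(p,p')$ as $n\to\pm\infty$. So proposition~\ref{P:y}(a) and (F1) give a constant $L$ such that
\begin{equation}\label{E:Lip}
d^\pm\big(y_x^\pm(p),y_x^\pm(p')\big)\leqslant L\,d^\pm(p,p').
\end{equation}
In particular, we can regard $y^\pm_x$ as a Lipschitz map $T^\pm\to\overline T^\pm$.

\begin{lemma}\label{L:metric}
Let $D$ be a $\pi'$-invariant pseudo-metric on $\tS$, such that $D\leqslant L\,d^+$ and $D(\phi p,\phi p')=\lambda D(p,p')$. There is a constant $\theta\geqslant0$ such that $D(p,p')=\theta\,d^+(p,p')$ whenever $p$ and $p'$ are the endpoints of a regular horizontal segment.
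\end{lemma}

\begin{proof}
Let $r>0$. If $p$ is the midpoint of a regular horizontal segment $[p_1,p_2]$ of length $2r$, put $m_r(p)=D(p_1,p_2)/2r$. This defines a continuous function, bounded by $L$, on an open subset of full area of $\Sigma'$. One has $m_{\lambda r}\circ\phi=m_r$.

Kirchheim's metric differentiation theorem \cite{Kirchheim} implies that, for a Lipschitz map $c$ from an interval to a metric space, the distance from $c(s-r)$ to $c(s+r)$, divided by $2r$, has a limit as $r\to0$ for almost every $s$. By Fubini's theorem, $m_r$ converges almost everywhere on $\Sigma'$ as $r\to0$. The limit is $\phi$-invariant, so by (F4) it is a constant $\theta$. Since $\phi$ preserves area,
$$\int_{\Sigma'}|m_r-\theta|=\int_{\Sigma'}|m_{\lambda^{-n}r}-\theta| ,$$
and the right hand side tends to $0$ as $n\to\infty$, by dominated convergence. By continuity, $m_r=\theta$ wherever it is defined.
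\end{proof}

\begin{prop}\label{P:stretch}
For almost every $x$ there are numbers $\theta^+(x),\theta^-(x)\geqslant0$ such that $y^\pm_x\colon T^\pm\to\overline T^\pm$ multiplies all distances by $\theta^\pm(x)$.
\end{prop}

\begin{proof}
We treat $y^+_x$; the other case follows by inverting $F$ and $\phi$. For $p,p'\in\tS$, the function
$$\Delta_{p,p'}(x)=d^+\big(y^+_x(p),y^+_x(p')\big)$$
is $\Pi$-invariant, so it is a continuous function on $X$. Let $D(p,p')$ be its norm in $L^2(X,\mu)$. By (\ref{E:exact}), (\ref{E:Lip}) and the invariance of $\mu$, the pseudo-metric $D$ satisfies the hypotheses of lemma~\ref{L:metric}. So if $p_1,p_2,p_3$ lie in this order on a regular horizontal segment, then
$$\|\Delta_{p_1,p_3}\|\leqslant\|\Delta_{p_1,p_2}+\Delta_{p_2,p_3}\|\leqslant\|\Delta_{p_1,p_2}\|+\|\Delta_{p_2,p_3}\|=\|\Delta_{p_1,p_3}\| .$$
Equality in the first place gives $\Delta_{p_1,p_3}=\Delta_{p_1,p_2}+\Delta_{p_2,p_3}$ almost everywhere. Equality in the second place shows that the two summands are proportional in $L^2$, and their norms are proportional to the lengths of the two segments. Therefore the element
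$$\theta_I=\Delta_{p,p'}/d^+(p,p')\ \in\ L^2(X,\mu),$$
associated to a regular horizontal segment $I=[p,p']$, does not change if we pass to a subsegment. It depends only on $\pr^+(I)$, so it is the same for all horizontal segments in a flat rectangle without singularities. The complement of the singularities in $\tS$ is connected, so $\theta_I$ is a single function $\theta^+$, independent of $I$.

Using a countable dense family of segments and continuity, we see that for almost every $x$ the map $y^+_x$ multiplies distances by $\theta^+(x)$ on the projection of every regular horizontal segment. By (F3), it does so locally on every arc of $T^+$. A local geodesic in an $\R$-tree is a geodesic, so the result follows.
\end{proof}

Let $\Lambda_\phi$ be the geodesic lamination of $\tS$ obtained by straightening the vertical foliation. We regard it as a closed set of pairs of points of $\partial\tS$.

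\begin{prop}\label{P:affine}
For almost every $x$, the map $y_x$ is a quasi-isometry of $\tS$, and its boundary homeomorphism preserves $\Lambda_\phi$.
\end{prop}

\begin{proof}
Take $x$ as in proposition~\ref{P:stretch}, and write $\theta^\pm=\theta^\pm(x)$. If both numbers vanish, then $y_x$ is bounded by (F1), contradicting proposition~\ref{P:Brouwer}.

Suppose that only one of them vanishes, say $\theta^-=0<\theta^+$. By (F2), for every $R$ there is an infinite bounded subset of $T^+$ whose points are at mutual distances at least $R$: leave the projection of a horizontal segment at each of its branch points, and go on for a distance $R$. Choose one preimage in $\tS$ of each point. If $R$ is large, the images of these points under $y_x$ are at mutual $d_1$-distances at least $1$, and they form a $d_1$-bounded set. This is impossible, because $d_1$ is proper.

So $\theta^+,\theta^->0$. Every point of $T^\pm$ is interior to an arc, and the interior of an arc of $\overline T^\pm$ is contained in $T^\pm$. Hence $y_x^\pm$ takes values in $T^\pm$. Let $p\in\tS$ lie on no singular leaf, and consider the vertical leaf $v=y^+_x(p)$ and the horizontal leaf $h=y^-_x(p)$. We claim that they meet.

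By (F1), each of the four quadrants at $p$ contains points $p'$ with both $d^+(p,p')$ and $d^-(p,p')$ arbitrarily large: follow a flat geodesic ray of slope $\pm1$. For such a point, $\pr^\pm y_x(p')$ and $y_x^\pm(p')$ lie in the same component of $T^\pm\setminus\{y_x^\pm(p)\}$. So there are distinct components $V_1,V_2$ of $\tS\setminus v$, and distinct components $H_1,H_2$ of $\tS\setminus h$, such that all four sets $V_i\cap H_j$ are nonempty. If $h$ were disjoint from $v$, it would miss one of the $V_i$, and this connected set could not meet both $H_1$ and $H_2$. This proves the claim.

The intersection is a single point $A(p)$, since $d_1$ is a metric. The map $A$ is defined on a dense set and multiplies $d^\pm$ by $\theta^\pm$. So it extends to a bi-Lipschitz embedding of $(\tS,d_1)$ into itself, with $A\approx y_x$. Its image is closed, and it is open by invariance of domain. Thus $A$ is a homeomorphism. It permutes the vertical leaves, as these are the classes of points at $d^+$-distance zero. Hence its boundary map preserves $\Lambda_\phi$.
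\end{proof}

\subsection{All pseudo-Anosov maps at once}

\begin{lemma}\label{L:circle}
Let $\eta$ be a homeomorphism of $\partial\tS$ which preserves $\Lambda_\phi$ for every admissible pair $(F,\phi)$. Then there is $a\in\pi$ such that $a^{-1}\eta$ either is the identity or has no fixed point.
\end{lemma}

\begin{proof}
We first show that $\eta$ permutes the lifts of every simple closed geodesic $e\subset\Sigma$. Let $\Lambda$ be the projection to $\Sigma$ of some $\Lambda_\phi$, and let $T_e$ be the Dehn twist along $e$. The set of trivalent pseudo-Anosov classes in $\I(\Sigma)$ is invariant under conjugation, so $\eta$ preserves the lift of $T_e^n(\Lambda)$ for every $n$. It therefore preserves the lift of the Hausdorff limit $\Lambda_\infty$ of a subsequence. Now $e$ cuts $\Lambda$ into arcs which fall into finitely many isotopy classes, and twisting does not change these classes. So $\Lambda_\infty$ consists of $e$ and a nonempty finite set of isolated leaves spiralling onto $e$. The lifts of $e$ are exactly the non-isolated leaves of the lift of $\Lambda_\infty$, so $\eta$ permutes them.

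Let $e$ and $e'$ be simple closed geodesics meeting exactly once, and let $\ell,\ell'$ be lifts which cross. The group $\pi$ acts transitively on such pairs of lifts. So there is $a\in\pi$ such that $\eta_0=a^{-1}\eta$ preserves both $\ell$ and $\ell'$. Their endpoints cut the circle into four open arcs.

Let $b,b'\in\pi$ be primitive elements with axes $\ell,\ell'$. The product $bb'$ represents a simple closed curve. Its attracting point lies in the arc between those of $b$ and $b'$, and its repelling point lies in the opposite arc. If $\eta_0$ reversed orientation, it would send the axis of $bb'$ to a line joining the other two arcs. Two lifts of a simple geodesic would then cross, which is absurd. So $\eta_0$ preserves orientation. If it exchanges the endpoints of $\ell$, it has no fixed point, and we are done.

Otherwise $\eta_0$ fixes all four endpoints. Call a line {\em fixed} if $\eta_0$ fixes both of its endpoints. Suppose that two fixed lines $\ell_1,\ell_2$ cross, and consider the lifts of a simple closed geodesic which cross $\ell_1$. Their endpoints form an invariant, closed, discrete subset of each of the two open intervals bounded by the ends of $\ell_1$. On each interval $\eta_0$ is increasing and has a fixed point, so it fixes this subset pointwise. Hence all these lifts are fixed. Now complete $e,e'$ to a finite filling family of simple closed geodesics. The union of their lifts is connected, so by induction all the lifts are fixed. Their endpoints are dense, so $\eta_0$ is the identity.
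\end{proof}

\begin{proof}[Proof of theorem~\ref{T:follow}]
There are only countably many laminations $\Lambda_\phi$. So by proposition~\ref{P:affine}, for almost every $x$ the map $y_x$ is a quasi-isometry whose boundary map $\eta$ satisfies the hypothesis of lemma~\ref{L:circle}. By proposition~\ref{P:Brouwer}, $a^{-1}\eta$ has a fixed point for every $a\in\pi$. Hence $\eta$ is the boundary map of some $a(x)\in\pi$, and $y_x$ is at bounded distance from $a(x)$.

Distinct deck transformations are at unbounded distance, so $a(x)$ is unique. For each $a\in\pi$, the set of those $x$ with $\sup_p d(y_x(p),ap)<\infty$ is a countable union of closed sets, so the function is Borel. Finally, by proposition~\ref{P:y}(c), the map $y_{Fx}$ is at bounded distance from the lifted homeomorphism $f_\alpha\,a(x)\,f_\beta^{-1}$. The latter induces the inner automorphism $\alpha(F)a(x)\beta(F)^{-1}$, and this gives (\ref{E:a}).
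\end{proof}

\section{Two tubes}\label{S:two}

It remains to see that a point cannot travel with two tubes, when one of them moves and the other stands still.

\begin{proof}[Proof of theorem~\ref{T:main}]
As before, we can assume that $\Gamma$ has finite index in $\I(S)$. Suppose that it preserves a Borel probability measure $\mu$ on $X$. Choose disjoint tubes $Z_1$ and $Z_2$, with the base point of $S$ in $Z_2$, and use the constant path to define $\rho$ for $Z_2$. Subscripts will indicate the tube to which an object belongs. Theorem~\ref{T:follow} provides Borel functions $a_1$ and $a_2$, defined almost everywhere on $\tX$.

The group
$$H=H_1(S;\Z)\big/\big(H_1(Z_1;\Z)+H_1(Z_2;\Z)\big)\ \cong\ \Z^{2g-4}$$
is nontrivial, and it is a quotient of the fundamental groups of both $\Sigma_1$ and $\Sigma_2$. We write $[\,\cdot\,]$ for images in $H$, and define
$$\delta(x)=[a_1(x)]-[a_2(x)].$$
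For $w\in\Pi$, equation (\ref{E:a}) reads $a_i(wx)=\rho_i(w)a_i(x)$. Since $[\rho_1(w)]=[\rho_2(w)]$, the function $\delta$ descends to $X$.

Push $Z_1$ along a loop which avoids $Z_2$ and is nontrivial in $H$. A positive power $P$ of this mapping class lies in $\Gamma$. Then $P\in G_1\cap\Gamma_{Z_2}$, and $c=[\beta_1(P)]$ is a nonzero element of $H$. The pushing homeomorphism fixes $Z_2$ pointwise, so it induces an automorphism $\tld P$ of $\Pi$, which is a preimage of $P$.

When $Z_1$ is replaced by a disk, this homeomorphism becomes isotopic to the identity relative to $Z_2$. So $\alpha_1(\tld P)=1$, and (\ref{E:a}) gives
$$[a_1(\tld Px)]=[a_1(x)]-c .$$
On the other hand $\alpha_2(\tld P)=\beta_2(\tld P)$, because the base point lies in $Z_2$. So $a_2(\tld Px)$ is the image of $a_2(x)$ under this automorphism, which acts trivially on homology since $P\in\I(S)$. Thus
$$[a_2(\tld Px)]=[a_2(x)] .$$
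It follows that $\delta(Px)=\delta(x)-c$ for almost every $x\in X$. Hence $\delta_*\mu$ is a probability measure on $\Z^{2g-4}$ which is invariant under a nonzero translation. There is no such measure, and the theorem is proved.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CM} L.~Chen, V.~Markovic, {\em Non-realizability of the Torelli group as area-preserving homeomorphisms}, J. London Math. Soc. 102 (2020).

\bibitem{CS} L.~Chen, N.~Salter, {\em The Birman exact sequence does not virtually split}, Math. Res. Lett. 28 (2021).

\bibitem{Farb} B.~Farb, {\em Some problems on mapping class groups and moduli space}, Proc. Sympos. Pure Math. 74, Amer. Math. Soc. (2006).

\bibitem{FM} B.~Farb, D.~Margalit, {\em A primer on mapping class groups}, Princeton University Press (2012).

\bibitem{Fathi} A.~Fathi, {\em Homotopical stability of pseudo-Anosov diffeomorphisms}, Ergodic Theory Dynam. Systems 10 (1990).

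\bibitem{FLP} A.~Fathi, F.~Laudenbach, V.~Po\'enaru, {\em Travaux de Thurston sur les surfaces}, Ast\'erisque 66--67 (1979).

\bibitem{GM} F.~Gardiner, H.~Masur, {\em Extremal length geometry of Teichm\"uller space}, Complex Variables Theory Appl. 16 (1991).

\bibitem{GW} J.~Gonz\'alez-Meneses, B.~Wiest, {\em On the structure of the centralizer of a braid}, Ann. Sci. \'Ecole Norm. Sup. 37 (2004).

\bibitem{Handel} M.~Handel, {\em Global shadowing of pseudo-Anosov homeomorphisms}, Ergodic Theory Dynam. Systems 5 (1985).

\bibitem{Kirchheim} B.~Kirchheim, {\em Rectifiable metric spaces: local structure and regularity of the Hausdorff measure}, Proc. Amer. Math. Soc. 121 (1994).

\bibitem{LW} M.~Luo, T.~Watanabe, {\em On the Birman exact sequence of the subgroups of the mapping class group of genus three}, preprint (2025).

\bibitem{MT} K.~Mann, B.~Tshishiku, {\em Realization problems for diffeomorphism groups}, Proc. Sympos. Pure Math. 102, Amer. Math. Soc. (2019).

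\bibitem{Markovic} V.~Markovic, {\em Realization of the mapping class group by homeomorphisms}, Invent. Math. 168 (2007).

\bibitem{MS} V.~Markovic, D.~\v{S}ari\'c, {\em The mapping class group cannot be realized by homeomorphisms}, preprint (2008).

\bibitem{Mess} G.~Mess, {\em Unit tangent bundle subgroups of the mapping class groups}, preprint (1990).

\bibitem{Morita} S.~Morita, {\em Characteristic classes of surface bundles}, Invent. Math. 90 (1987).

\end{thebibliography}
\end{document}
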